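\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{con}[theo]{Convention}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\val{{\rm val}}
\newcommand\Sel{{\rm Sel}}
\newcommand\Gal{{\rm Gal}}
\newcommand\Br{{\rm Br}}
\newcommand\Pic{{\rm Pic}}
\newcommand\inv{{\rm inv}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\LL{\mathcal L}

\begin{document}
\title{Cubic points and the index of diagonal quartic surfaces over the rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
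\maketitle

\begin{abstract}
We show that $100\%$ of the everywhere locally soluble diagonal quartic surfaces over $\Q$ with squarefree coefficients have a point of degree $1$ or $3$, and hence have index one. Squarefreeness can be replaced by a weaker, explicit parity condition. With no condition on the coefficients, $100\%$ of the everywhere locally soluble surfaces have a point of degree at most $2$. Almost all of these $K3$ surfaces have Picard rank one over $\Q$. The proof uses the recent $2$-converse theorem for elliptic curves.
\end{abstract}

\section{Introduction}

A conjecture of Colliot-Th\'el\`ene--Sansuc and Kato--Saito predicts that a smooth projective variety over a number field has a zero-cycle of degree one as soon as its Brauer--Manin set is non-empty (see \cite[Conj.~1.2]{CSS}). We study this prediction for the $K3$ surfaces over $\Q$
$$X_\alpha:\ ax^4+by^4+cz^4+dw^4=0,\qquad \alpha=(a,b,c,d)\in(\Z\setminus\{0\})^4 .$$
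The index of $X_\alpha$ is $1$, $2$ or $4$, and Ieronymou \cite[\S1]{Ie} asks when it equals $1$. About $24\%$ of these surfaces are everywhere locally soluble \cite{BBL}. For general $\alpha$ the Brauer group does not obstruct the Hasse principle \cite{Br}, so local solubility should almost always force index one.

Little is known in this direction. Swinnerton-Dyer \cite{SD00} obtained rational points when $abcd$ is a square, under further conditions, assuming Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. Colliot-Th\'el\`ene and Skorobogatov \cite{CS} have deduced from the $2$-converse theorem the Hasse principle for certain Kummer surfaces and elliptic $K3$ surfaces. A conditional theorem for zero-cycles on the surfaces $y^2=f_1(x_1)f_2(x_2)$ is proved in \cite{CSS}. None of this applies to a general $X_\alpha$: its Picard group is $\Z$, so it has neither a genus one fibration nor a Kummer structure over $\Q$. Cubic points on individual diagonal quartic curves and surfaces are studied in \cite{BLM}, \cite{Ca85}, \cite{BX}. As far as we know, it had not been proved that a positive proportion of the $X_\alpha$ have index one.

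We order quadruples by $|\alpha|=\max(|a|,|b|,|c|,|d|)$. Our main result is the following.

\medskip
\noindent\textbf{Theorem A.}
{\it Among the everywhere locally soluble surfaces $X_\alpha$ with $a,b,c,d$ squarefree, $100\%$ have a closed point of degree $1$ or $3$. The same holds with ``pairwise coprime'' in place of ``squarefree''. In particular, a positive proportion of all diagonal quartic surfaces over $\Q$ have index one.}
\medskip

The hypotheses on the coefficients serve only to verify a parity condition. We call $\alpha$ \emph{balanced} when this condition holds (Definition \ref{bal}).

\medskip
\noindent\textbf{Theorem B.}
{\it Outside a set of $\alpha$ of density zero, every everywhere locally soluble $X_\alpha$ with $\alpha$ balanced has a closed point of degree $1$ or $3$.}
\medskip

The first half of the argument needs no parity condition and gives the following.

\medskip
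\noindent\textbf{Theorem C.}
{\it Among all everywhere locally soluble diagonal quartic surfaces over $\Q$, $100\%$ have a closed point of degree at most $2$.}
\medskip

We use the following case of the $2$-converse theorem \cite[Thm.~1.1]{OA}, in the form given in \cite[Thm.~1.2, Cor.~1.3]{CS}.

\begin{theo}\label{conv}
Let $F/\Q$ be an elliptic curve with $F(\Q)[2]\cong\Z/2$ and $\dim_{\F_2}\Sel_2(F)=2$. Then $F$ has rank one and $\Sha(F)[2^\infty]=0$.
\end{theo}

\begin{rem}
\begin{itemize}
\item[(i)] The paper \cite{OA} is a recent preprint. We need Theorem \ref{conv} only for the curves $y^2=x^3+Ax$. It also follows from the finiteness of $\Sha(F)[2^\infty]$.
\item[(ii)] We do not produce rational points, and the exceptional sets are not explicit. Unbalanced surfaces exist (Remark \ref{unbal}), and for them we only obtain Theorem C.
\end{itemize}
\end{rem}

We look for points on the plane sections $ax^4+by^4+nz^4=0$, where $n$ is a value of the binary form with coefficients $c,d$. The Jacobian of such a curve is isogenous to a product of three elliptic curves. Two successive quadratic twists, one for a genus one quotient and one for a Prym surface, give integers $n$ for which the curve has a cubic point. For almost all $\alpha$ the construction needs only very small auxiliary primes, so these $n$ form a fairly dense set. We then show that almost every form $cz^4+dw^4$ takes a value in this set.

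The descent belongs to the method of Swinnerton-Dyer \cite{SD00}, \cite{SD01}. We lower Selmer ranks as in Mazur--Rubin \cite{MR}, using pairs of primes as in Klagsbrun \cite{Kl}. The variation of the Cassels--Tate pairing under twisting comes from Smith \cite{Sm}, Harpaz \cite{Ha} and Morgan \cite{Mo}; Proposition \ref{lift} is a version with local conditions. The use of zero density estimates to make Chebotarev's theorem effective for almost all fields follows \cite{PTW}. For other uses of averaging over coefficients see \cite{BD}, \cite{SS}.

In \S2 we make the local computations and study the parity condition. In \S3 we prove general results on quadratic twists, which we apply to diagonal quartic curves in \S4. The two analytic results are in \S5, and \S6 contains the proofs of Theorems A, B and C.

\section{Local computations}

We write $k^*/2$ for $k^*/k^{*2}$. Hilbert symbols $(\ ,\ )_v$ and Legendre symbols take values in $\F_2$. Put
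$$F_A:\ y^2=x^3+Ax,\qquad E_A=F_{-4A}.$$
On either curve let $T=(0,0)$, and let $\phi:E_A\to F_A$ and $\psi:F_A\to E_A$ be the isogenies with kernel $\la T\ra$. Let $L_v(A)\subset\Q_v^*/2$ be the image of $F_A(\Q_v)$ under the connecting map of $\phi$. A class $u$ lies in $L_v(A)$ if and only if the curve $Z^2=ux^4+(A/u)y^4$, whose Jacobian is $E_A$, has a $\Q_v$-point. By local duality $L_v(A)^\perp=L_v(-4A)$. Put
$$m_v(A)=\dim L_v(A)-1,\qquad m(A)=\sum\nolimits_v m_v(A).$$
The following lemma is a standard computation (cf.\ \cite{BS}).

\begin{lem}\label{loc}
\begin{itemize}
\item[(i)] $L_\infty(A)=\la A\ra$.
\item[(ii)] Let $p$ be odd. If $4\mid\val_p(A)$, then $L_p(A)$ is the group of unit classes. Otherwise it is generated by $A$ and, when $-A$ is a square, by $\sqrt{-A}$. Thus $m_p(A)=0$ unless $p\equiv3$ and $\val_p(A)\equiv2 \bmod 4$. In that case $m_p(A)$ is $1$ if $-A$ is a square and $-1$ if not.
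\item[(iii)] For $A\in\Z_2^*$, the dimension of $L_2(A)$ is $0$ if $A\equiv1,9$, is $1$ if $A\equiv3,5,13,15$, and is $2$ if $A\equiv7,11\bmod 16$. If $\val_2(A)=1$, it is $2$.
\end{itemize}
\end{lem}

For $\tau\in\Q_2^*$ put
$$e(a,b;\tau)=\mathbf 1_{ab<0}+\#\{p\equiv3\bmod4:\ 4\nmid\val_p(a/b)\}+m_2(-a^2b\tau)+m_2(-ab^2\tau).$$

\begin{defi}\label{bal}
The pair $(a,b)$ is \emph{balanced} for $X_\alpha$ if there is a point of $X_\alpha(\Q_2)$ with $\tau=ax^4+by^4\ne0$ and $e(a,b;\tau)$ even. The quadruple $\alpha$ is \emph{balanced} if one of its six pairs of coefficients is balanced.
\end{defi}

\begin{lem}\label{par}
If the curve $ax^4+by^4=tz^4$, $t\in\Q^*$, is everywhere locally soluble, then $m(-a^2bt)+m(-ab^2t)\equiv e(a,b;t)\bmod2$.
\end{lem}

\begin{proof}
We use Lemma \ref{loc}. The real place contributes $\mathbf 1_{ab<0}$, and the primes $p\equiv1\bmod4$ contribute nothing. Let $p\equiv3\bmod4$. If $\val_p(a)\equiv\val_p(b)\bmod4$, the two local terms have the same parity. Otherwise solubility forces $\val_p(t)\equiv\val_p(a)$ or $\val_p(b)\bmod 4$, and then exactly one of $a^2bt$, $ab^2t$ has valuation $2\bmod4$.
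\end{proof}

\begin{prop}\label{two}
Suppose that $X_\alpha(\Q_2)\neq\emptyset$. Suppose also that, for $p=2$ and for each $p\equiv3\bmod4$, the $p$-adic valuations of $a,b,c,d$ take at most two values modulo $4$. Then $\alpha$ is balanced.
\end{prop}

\begin{proof}
Write $\alpha=(a_1,\dots,a_4)$ and $\varepsilon(A)=\dim L_2(A)\bmod 2$, so that $\varepsilon(-4A)=1+\varepsilon(A)$. For a $2$-adic point with terms $u_i=a_ix_i^4$ and $u_i+u_j\ne0$ put
$$\varepsilon_{ij}=\varepsilon\big(-a_i^2a_j(u_i+u_j)\big)+\varepsilon\big(-a_ia_j^2(u_i+u_j)\big).$$
If $u_iu_j\neq0$ we may replace $a_i,a_j$ by $u_i,u_j$, and then rescale all the $u_i$ by a common factor.

Suppose that no pair is balanced. Then $\varepsilon_{ij}$ does not depend on the point. By hypothesis, the first two terms of $e$ have even sum over the three pairs in any triple. Hence
\begin{equation}\label{tri}
\varepsilon_{ij}+\varepsilon_{jk}+\varepsilon_{ik}=1\quad\text{for all distinct } i,j,k.
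\end{equation}
If the curve $x_4=0$ has a $2$-adic point, it has one with $u_1u_2u_3\ne0$. Then $\varepsilon_{12}=\varepsilon(u_1^2u_2u_3)+\varepsilon(u_1u_2^2u_3)$, and similarly for $\varepsilon_{13},\varepsilon_{23}$, which contradicts (\ref{tri}). So no $2$-adic point has a zero coordinate.

Scale the $u_i$ to have least valuation $0$. Since $1+16\Z_2$ consists of fourth powers, no $u_i$ and no $(u_i+u_j)/u_i$ is divisible by $16$. An even number of the $u_i$ are units, so we may assume that the valuations are $0,0,k,k$. For two terms of equal valuation put $n_{ij}=\val_2(1+u_j/u_i)\in\{1,2,3\}$. Note that $n_{12}=n_{34}+k$.

Let $\tau=u_1+u_2$. Replacing $u_1,u_3$ by $u_1+8\tau,u_3-8\tau$ gives another point, with $9\tau$ in place of $\tau$. For odd $A$ we have $\varepsilon(9A)\ne\varepsilon(A)$ exactly when $A\equiv3\bmod4$. So this changes $\varepsilon_{12}$ if $n_{12}=2$, and changes $\varepsilon_{34}$ if $n_{34}=2$. When $k=0$ the same applies to every partition into pairs. Therefore all $n_{ij}$ are odd, and the corresponding $\varepsilon_{ij}$ vanish.

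This excludes $k=0$ by (\ref{tri}), so $k=2$, $n_{12}=3$ and $n_{34}=1$. After possibly exchanging $u_1,u_2$ and rescaling, $u_1=1$ and $u_j=4r_j$ with $r_j\equiv1\bmod4$ for $j=3,4$. Then $\varepsilon_{1j}=1+\varepsilon(5r_j)+\varepsilon(-5r_j^2)$, which vanishes for each of $r_j\equiv1,5,9,13\bmod16$. Thus $\varepsilon_{13}=\varepsilon_{14}=\varepsilon_{34}=0$, contradicting (\ref{tri}).
\end{proof}

\begin{rem}\label{unbal}
If all four coefficients are $1\bmod4$, then $e(a,b;\tau)$ has the parity of the number of $p\equiv3\bmod4$ with $\val_p(a/b)\equiv2\bmod4$. Using primes with valuations $(0,2,1,1)$, in various orders, one can make this number odd for all six pairs.
\end{rem}

\section{Selmer groups of quadratic twists}

Let $\Gamma=\Gal(\overline\Q/\Q)$, and let $\chi_u:\Gamma\to\F_2$ be the character attached to $u\in\Q^*/2$. In this section we fix the following.
\begin{itemize}
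\item $\Omega/\Q$ is a finite Galois $2$-extension containing $\zeta_8$, with absolute Galois group $\Gamma_\Omega$. We put $\Delta=\ker(\Q^*/2\to\Omega^*/2)$.
\item $S$ is a finite set of places containing $\infty$ and the primes ramified in $\Omega$.
\item $t_0\notin\Delta$ is a squarefree $S$-unit.
\item $A_j$ are one or two $S$-units which are fourth powers in $\Omega$, such that the $-A_j$ are independent in $\Q^*/2$. We put $F_j=F_{A_j}$. The $4$-torsion of $F_j$ and of $E_{A_j}$ is defined over $\Omega$.
\end{itemize}

\begin{con}\label{step}
Let $\Sigma$ be the set of all places that have occurred so far, and let $\Omega_\Sigma$ be the maximal multiquadratic extension of $\Omega$ unramified outside $\Sigma$. To \emph{choose a prime with Frobenius} $g\in\Gamma$ means to take any prime $q\notin\Sigma$, with a place of $\overline\Q$ above it, whose Frobenius agrees with $g$ on $\Omega_\Sigma$. We then add $q$ to $\Sigma$. We call this a \emph{step}. All new primes are obtained in this way.
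\end{con}

An integer $t$ is \emph{admissible} if $t/t_0$ is a square at all places of $S$ and is a product of distinct primes outside $S$ that split completely in $\Omega$. We call these the \emph{twisting primes} of $t$. A superscript $t$ denotes the quadratic twist.

At a twisting prime $q$, the group $F_j^t(\Q_q)/2$ is represented by the $2$-torsion points, and their halves lie in $F_j(\Q_q)$. So the Kummer image is $\chi_t\otimes F_j[2]$, and $L_q(A_jt^2)=L_q(A_jt^2)^\perp=\la t\ra$. Similarly, the Kummer class $\delta^t$ of $T\in F_j^t(\Q)$ restricts to $\chi_tT$ on $\Gamma_\Omega$. Let
$$\nu:H^1(\Q,F_j[2])\to\Q^*/2$$
be induced by $F_j[2]\to F_j[2]/\la T\ra$. Its image consists of norms from $\Q(\sqrt{-A_j})$. Its kernel consists of the classes $\chi_uT$, and $\chi_uT=0$ exactly when $u\in\la-A_j\ra$. The same statements hold for $E_{A_j}$, with $A_j$ in place of $-A_j$.

\subsection{Descent by $2$-isogeny}

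The space $W=\bigoplus_{v\in S}\Q_v^*/2$ has dimension $2|S|$. The sum of the Hilbert symbols is a non-degenerate symmetric form $(\ ,\ )$ on it. The $S$-units modulo squares form a Lagrangian subspace $U$, which contains $\Phi=\Delta\la t_0\ra$. Put
$$L_j=\bigoplus\nolimits_{v\in S}L_v(A_jt_0^2),\qquad m_j=m(A_jt_0^2)=\dim L_j-|S|.$$
For admissible $t$, let $R_t\subset\Q^*/2$ be the group of classes that lie in $\la t\ra$ at the twisting primes and have even valuation at the other primes outside $S$. The Selmer groups of $\phi$ and $\psi$ for $F_j^t$ are the preimages in $R_t$ of $L_j$ and $L_j^\perp$. We say that $t$ \emph{realises} a subspace $\Lambda\subset W$ if localisation is an isomorphism $R_t\to\Lambda$. We then identify these two groups.

\begin{lem}\label{real}
Every Lagrangian $\Lambda\supset\Phi$ is realised by an admissible $t$, obtained in at most $|S|$ steps.
\end{lem}

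\begin{proof}
Let $I\subset W$ be the sum of the groups of unit classes at the odd primes. It is isotropic, $U\oplus I=\la-1,2\ra^\perp\supset\Lambda$, and $I$ is dual to $U/\la-1,2\ra$. Let $I_\Lambda$ be the projection of $\Lambda$ to $I$; it is orthogonal to $\Phi$. Since $\Lambda$ is Lagrangian, there is a symmetric form $\beta$ on $I_\Lambda$ such that
$$\Lambda=\{u+e:\ u\in U,\ e\in I_\Lambda,\ (u,e')=\beta(e,e')\text{ for all }e'\in I_\Lambda\}.$$
Take a basis $e_1,\dots,e_r$ of $I_\Lambda$. Take $e_{r+1}\in I$ orthogonal to $\Delta$ with $(t_0,e_{r+1})=1$, and let $e_0=e_1+\dots+e_{r+1}$.

Let $f_0,\dots,f_{r+1}$ be the standard basis of $\F_2^{r+2}$, let $f$ be their sum, and put $e(n)=\sum n_ie_i$. Define a symmetric form $\gamma$ on the basis $f,f_1,\dots,f_{r+1}$ by
$$\gamma(f,n)=(t_0,e(n)),\qquad \gamma(f_i,f_k)=\beta(e_i,e_k)\ \ (1\le i,k\le r),\qquad \gamma(f_{r+1},f_i)=0\ \ (i\ge1).$$
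Choose primes $q_0,\dots,q_{r+1}$ split in $\Omega$ such that $(\frac u{q_i})=(u,e_i)$ for $u\in U$ and $(\frac{q_k}{q_i})=\gamma(f_i,f_k)$ for $k<i$. By reciprocity $q_i$ has image $e_i$ in $W$. So $t=t_0\prod q_i$ is admissible.

For $u\in U$, the class $u\prod q_k^{n_k}$ lies in $\la t\ra$ at $q_i$ if and only if
$$(u,e_i)=\sum_{k\ne i}n_k\gamma(f_i,f_k)+n_i\Big((t_0,e_i)+\sum_{k\ne i}\gamma(f_i,f_k)\Big)=\gamma(n,f_i).$$
So it lies in $R_t$ if and only if $(u,e(n'))=\gamma(n,n')$ for all $n'$. For $n'=f$ this says that $e(n)\in I_\Lambda$. For $n'=f_1,\dots,f_r$ it then says that $u+e(n)\in\Lambda$. For $n'=f_{r+1}$ it selects exactly one of the two vectors $n,n+f$ with a given image under $e$.
\end{proof}

\begin{lem}\label{lag}
Let $\Phi'\supset\Phi$ be isotropic and put $k_j=m_j-\dim(L_j\cap\Phi')+\dim(L_j^\perp\cap\Phi')$. If $\sum_j2^{-k_j}\le1$, there is a Lagrangian $\Lambda\supset\Phi'$ with $\Lambda\cap L_j^\perp=\Phi'\cap L_j^\perp$ for all $j$.
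\end{lem}

\begin{proof}
Since $(u,u)=(u,-1)$, the space $\Phi'^\perp/\Phi'$ is symplectic, say of dimension $2n$. The image of $L_j^\perp\cap\Phi'^\perp$ in it has dimension $n-k_j$. A given non-zero vector lies in a proportion $1/(2^n+1)$ of the Lagrangians. Hence some Lagrangian meets all these images trivially.
\end{proof}

\subsection{The $2$-Selmer group}

In this subsection $\Lambda\supset\Phi$ is a Lagrangian, and we assume that for all $j$
\begin{equation}\label{hyp}
\Lambda\cap L_j^\perp=\la-A_j\ra,\qquad m_j\text{ is odd},\qquad \dim(L_j\cap\Delta)\le2.
\end{equation}
Then $\dim(\Lambda\cap L_j)=m_j+1$ is even. If $t$ realises $\Lambda$, then $\nu$ embeds $\Sel_2(F_j^t)$ in $\Lambda\cap L_j$. By Cassels \cite{Ca}, the image is the kernel of the Cassels--Tate pairing on this group, which is alternating. So $\Sel_2(F_j^t)$ has even dimension, at least $2$, and it injects into $\bigoplus_{v\in S}H^1(\Q_v,F_j[2])$.

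\begin{lem}\label{pair}
Let $t$ realise $\Lambda$. Let $g,g'\in\Gamma_\Omega$ agree on all quadratic characters of $\Gamma$, with $\chi_t(g)=1$. Choose primes $q,q'$ with Frobenius $g,g'$, and put $t'=tqq'$.
\begin{itemize}
\item[(i)] $t'$ realises $\Lambda$, and $R_{t'}=\{u(qq')^{\chi_u(g)}:u\in R_t\}$.
\item[(ii)] If $x\mapsto(x(g),x(g'))$ has rank $r$ on $\Sel_2(F_j^t)$, then $\dim\Sel_2(F_j^{t'})\le\dim\Sel_2(F_j^t)+4-2r$.
\item[(iii)] If $x(g)=x(g')$ for all $x\in H^1(\Q,F_j[2])$, then $\dim\Sel_2(F_j^{t'})\le\dim\Sel_2(F_j^t)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $S'$ consist of $S$ and the twisting primes of $t$. By reciprocity $qq'$ is a square at all places of $S'$. So $t'$ is admissible and the local conditions on $S'$ are unchanged.

(i) Let $u$ be an $S'$-unit. The conditions at $q$ and $q'$ on $uq^nq'^{n'}$ say that $n$ and $n'$ both equal $\chi_u(g)+(n+n')(\frac{q}{q'})$. Equivalently, $n=n'=\chi_u(g)$.

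(ii) A new Selmer class has a pair of values $(n,n')\in F_j[2]^2$ on generators of inertia at $q,q'$. By reciprocity this pair is orthogonal to the image of the given map, so it lies in a space of dimension $4-r$. The classes with $n=n'=0$ form the kernel of the given map.

(iii) By (i) we have $n-n'\in\la T\ra$, so the classes with $n=n'$ form a subgroup of index at most $2$. By Poitou--Tate duality and the hypothesis, for each $n$ there is a class $z_n$ that is trivial on $S'$, unramified outside $S'\cup\{q,q'\}$, and has inertia values $(n,n)$. Subtracting $z_n$ from a class in our subgroup gives an element of $\Sel_2(F_j^t)$ with the same localisation on $S$. So the dimension grows by at most one. Since it is even, it does not grow.
\end{proof}

\begin{prop}\label{red}
Under (\ref{hyp}) there is an admissible $t$, obtained in $O(|S|)$ steps, which realises $\Lambda$ and has $\dim\Sel_2(F_j^t)=2$ for all $j$.
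\end{prop}

\begin{proof}
Start from Lemma \ref{real}, and suppose that $\dim\Sel_2(F_1^t)\ge4$, say. By (\ref{hyp}) there are Selmer classes $x_1,x_2$ such that the $u_i=\nu x_i$ are independent modulo $\Delta$. Take $g\in\Gamma_\Omega$ which is non-trivial on $\chi_t$ and on $\la\chi_{u_1},\chi_{u_2}\ra$. After a change of basis, $\chi_{u_1}(g)=1$ and $\chi_{u_2}(g)=0$. Take $g_2\in\Gamma_\Omega$ with $\chi_{u_2}(g_2)=1$. Take $h\in\Gamma$ acting non-trivially on $F_1[2]$ and trivially on $F_2[2]$, if there is a second curve.

Put $g'=g[h,g_2]$. For any class $x$ we have $x([h,g_2])=(h-1)x(g_2)$. Thus the map of Lemma \ref{pair}(ii) sends $\delta^t$ to $(T,T)$, sends $x_2$ to $(T,0)$ or $(0,T)$, and sends $x_1$ outside $\la T\ra^2$. Its rank is at least $3$, so the dimension for $F_1$ drops. By Lemma \ref{pair}(iii) the dimension for $F_2$ does not grow. The dimensions are at most $|S|$, and we repeat.
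\end{proof}

\subsection{Lifting torsors}

Let $G$ be a product of elliptic curves with good reduction outside $S$ and with $G[4]$ defined over $\Omega$. Let $\rho:G\to P$ be an isogeny with kernel $K\subset G[2]$, and define $\rho':P\to G$ by $\rho'\rho=2$. The dual of $K$ is $K^*=G[2]/K^\perp$. We assume that $K^*$ is an extension of a trivial Galois module by $\Z/2$.

This implies that $\Sha^1(\Q,K^*)=0$. Indeed, a locally trivial class comes from some $u\in\Q^*/2$ that lies everywhere locally in the image of the connecting map, and by Chebotarev's theorem $u$ lies in that image globally. By duality $\Sha^2(\Q,K)=0$.

Let $Y$ be a $P$-torsor with an involution $\iota$ compatible with $-1$. We make the following assumptions.
\begin{itemize}
\item The fixed points of $\iota$ are defined over $\Omega$.
\item A subgroup $\Gamma_0\subset\Gamma$ acts trivially on $K$ and transitively on these fixed points.
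\item We are given points $Q_v\in Y^{t_0}(\Q_v)$ for $v\in S$, and a subset $S_0\subset S$.
\end{itemize}
For admissible $t$ the torsor $Y^t$ is everywhere locally soluble: use a fixed point at the twisting primes, and Lang's theorem at the other primes outside $S$. A fixed point $y_0$ gives a cocycle $y(\sigma)=\sigma y_0-y_0\in P[2]$, which is the same for all twists. Put $\bar y=\rho'y$. This cocycle has values in $K$, and $\bar y(\Gamma_0)=K$.

A $\rho$-covering of $Y^t$ is given by a cocycle $\lambda$ with values in $\rho^{-1}(P[2])\subset G^t[4]$ that lifts $y$. A local point $Q_v$ determines a local lift $\lambda_v$, namely the covering to which it lifts. Translating $Q_v$ by $P^t(\Q_v)$ changes $\lambda_v$ by the Kummer image in $H^1(\Q_v,K)$. Replacing $Q_v$ by $\iota Q_v$ changes it by $\bar y$. A global lift $\lambda$ exists because $\Sha^2(\Q,K)=0$.

Let $\mathcal S^t\subset H^1(\Q,K^*)$ be the group of classes that come from $G^t(\Q_v)$ for $v\notin S_0$ and are orthogonal to $\bar y$ at each $v\in S_0$. For $x\in\mathcal S^t$ put
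$$o_t(x)=\sum\nolimits_v\inv_v\big((\lambda-\lambda_v)\cup x\big).$$
This does not depend on $\lambda$, nor on the points chosen outside $S_0$. If $x$ is a Selmer class, $o_t(x)$ is its Cassels--Tate pairing with $Y^t$ (see \cite[Ch.~I, \S6]{Mi}). In particular $o_t$ vanishes on the image of $G^t(\Q)$.

\begin{prop}\label{lift}
Let $t_1$ be admissible and $g\in\Gamma_\Omega$, and choose $q'$ with Frobenius $g$. Consider the integers $t=t_1q'q$, where $q$ is chosen with Frobenius $g\kappa$ and $\kappa\in[\Gamma_0,\Gamma_\Omega]$. Suppose that for all of them
\begin{itemize}
\item[(a)] $\mathcal S^t$ is generated by the image of $G^t(\Q)$ and by classes unramified at $q$;
\item[(b)] $o_t(x)=0$ for every $x\in\mathcal S^t$ that vanishes on $\Gamma_\Omega$.
\end{itemize}
Then, for a suitable $\kappa$, the torsor $Y^t$ has an everywhere locally soluble $\rho$-covering to which $Q_v$ or $\iota Q_v$ lifts for each $v\in S_0$.
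\end{prop}

\begin{proof}
By Poitou--Tate duality it suffices to make $o_t=0$. Let $S'$ consist of $S$ and the primes dividing $t_1q'$. The restriction of $\chi_t$ to the places of $S'$ does not depend on $q$. Let $\mathcal S^0\subset\mathcal S^t$ be the subgroup of classes unramified at $q$. The local condition at $q$ is $\chi_t\otimes K^*$, so for an unramified class it reads $x(g\kappa)=0$. As $\Gamma_0$ acts trivially on $K^*$, every class vanishes at $\kappa$. Hence $\mathcal S^0$ does not depend on $q$.

Fix $x\in\mathcal S^0$ and a cochain $\tilde y$ on $\Gal(\Omega/\Q)$ lifting $y$ to $G[4]$. Let $d_t$ be the coboundary for the action on $G^t[4]$. Then $d_t\tilde y=d_1\tilde y+\chi_t\cup\bar y$. By reciprocity,
\begin{equation}\label{ot}
o_t(x)=\sum\nolimits_v\inv_v\big((\tilde y-\lambda_v)\cup x+\eta\big)
\end{equation}
for any global $2$-cochain $\eta$ with values in $\F_2$ and $d\eta=d_t\tilde y\cup x$, since $(\tilde y-\lambda)\cup x$ is one such cochain.

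The class $\bar y\cup x$ is everywhere locally trivial. Let $\Gamma_{S'}$ be the Galois group of the maximal extension unramified outside $S'$. The maps $H^i(\Gamma_{S'},\F_2)\to H^i(\Gamma,\F_2)$ are injective for $i=2,3$. So there are cochains $\gamma_x$ and $\eta_1$ on $\Gamma_{S'}$ with $d\gamma_x=\bar y\cup x$ and $d\eta_1=d_1\tilde y\cup x$. We use $\eta=\eta_1+\chi_t\cup\gamma_x$ in (\ref{ot}).

The terms with $v\in S'$ do not depend on $q$. The terms with $v\notin S'\cup\{q\}$ vanish, because all the cochains are unramified there. At $q$, the cocycle $x$ is zero, $\eta_1$ is an unramified cocycle and $\gamma_x$ is an unramified character. So this term is $\gamma_x({\rm Frob}_q)$. The restriction of $\gamma_x$ to $\Gamma_\Omega$ is a homomorphism unramified outside $S'$. Therefore
$$o_t(x)=c(x)+\gamma_x(\kappa),$$
where $c(x)$ depends neither on $\kappa$ nor on $q$.

For $h\in\Gamma_0$ and $g_1\in\Gamma_\Omega$, the equation $d\gamma_x=\bar y\cup x$ gives $\gamma_x([h,g_1])=\la\bar y(h),x(g_1)\ra$. Since $\bar y(\Gamma_0)=K$, the common kernel of these linear forms on $\mathcal S^0$ consists of the classes that vanish on $\Gamma_\Omega$. By (b), the linear form $c$ is zero on this kernel. So $c$ is a sum of such forms, and for the corresponding product $\kappa$ of commutators $o_t$ vanishes on $\mathcal S^0$. By (a) it vanishes on $\mathcal S^t$.
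\end{proof}

\section{Cubic points on diagonal quartic curves}

Fix an integer $B\ge200$, and let $H$ be a large parameter. The \emph{type} of an odd prime dividing exactly one coefficient is the list of the Legendre symbols of $-1$, $2$ and the other three coefficients. We call $\alpha$ \emph{general} if
\begin{itemize}
\item[(G1)] $\val_p(abcd)\le B$ for $p\le B$, and $\val_p(abcd)\le1$ for $p>B$;
\item[(G2)] each coefficient has at least $10B$ prime factors in $(B,\log H]$ of each of the $32$ types.
\end{itemize}
Let $S_1$ consist of $\infty$, the primes $p\le B$ and the primes dividing $abcd$. Consider the curves
$$C_t:\ ax^4+by^4=tz^4,\qquad D_t:\ ax^4+by^4=tZ^2 .$$
The aim of this section is the following result.

\begin{theo}\label{desc}
Let $\alpha$ be general with $X_\alpha$ everywhere locally soluble. Let $\ell\notin S_1$ be a prime such that $\ell\equiv3\bmod4$ and $-ab$, $-cd$ are squares modulo $\ell$. Starting from $\Sigma=S_1\cup\{\ell\}$, in $O_B(|S_1|)$ steps with $[\Omega:\Q]\le2^{14}$, one obtains an integer $n=m\ell$ with the following properties.
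\begin{itemize}
\item[(i)] $0<|m|\ll_B(\log H)\prod q^3$, where $q$ runs over the primes chosen.
\item[(ii)] The equation $cz^4+dw^4=n$ has a real solution, and a primitive solution in $\Z_p$ for every $p$.
\item[(iii)] $C_{-n}$ has a point of degree at most $2$.
\item[(iv)] If the pair $(a,b)$ is balanced, $C_{-n}$ has a point of degree $1$ or $3$.
\end{itemize}
\end{theo}

We first find a rational point on some $D_t$. We then lift it to a divisor class of degree one on some $C_{ts^2}$.

\subsection{Local data}

For $v\in S_1$ choose a local point of $X_\alpha$ with
$$\tau_v=ax_v^4+by_v^4=-(cz_v^4+dw_v^4)\ne0,$$
and with $(z_v,w_v)$ primitive if $v$ is finite. If $(a,b)$ is balanced, we take $e(a,b;\tau_2)$ even. Only the class of $\tau_v$ modulo fourth powers matters, so by (G1) we may assume that $\val_p(\tau_p)=O_B(1)$ for $p\le B$. For $p>B$, the Weil bound lets us take all four coordinates to be units, and then $\tau_p$ is a unit.

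We make one exception. Fix a prime $p_*\mid a$ in $(B,\log H]$ with $p_*\equiv3\bmod4$ and $-cd$ a square modulo $p_*$. There both $\tau_{p_*}=b$ and $\tau_{p_*}=a$ are possible, and we choose between them later.

Let $\Pi_a$ be the set of primes $p>B$, $p\ne p_*$, dividing $a$. Let $\Pi_b$ be the set of primes $p>B$ dividing $b$. Modulo fourth powers, $\tau_p=b$ on $\Pi_a$ and $\tau_p=a$ on $\Pi_b$. Suppose that $t\in\Q^*$ and that $bt$ is a square on $\Pi_a$. For $u\in\la-1,2,a,b,c,d,t\ra$ and a fixed sign we have
\begin{equation}\label{types}
u\in\la\pm ab\ra\text{ at primes of $\Pi_a$ of every type}\ \Longrightarrow\ u\in\la\pm ab,bt\ra .
\end{equation}
Indeed, modulo $\la\pm ab,bt\ra$ we may assume that $u\in\la-1,2,b,c,d\ra$, and then $u$ is a square at primes of every type. The same holds with $a$ and $b$ exchanged.

Put $\theta=(-b/a)^{1/4}$ and $\theta'=(-d/c)^{1/4}$. Let $w_1,\dots,w_4$ be the points of $D_t$ with $Z=0$ and $x/y=\theta,-\theta,i\theta,-i\theta$.

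\begin{lem}\label{base}
Let $S\supset S_1$ be finite, and let $u_v\in\Q_v^*$, $v\in S$, satisfy $\sum(u_v,-ab)_v=\sum(u_v,-cd)_v=0$. One step gives a prime $q$ and a squarefree $S$-unit $u$ such that $uq=u_v$ in $\Q_v^*/2$ for all $v\in S$, and such that $-b/a$ and $-d/c$ are fourth powers in $\Q_q$. Moreover $(\frac{-1}q)=\sum(u_v,-1)_v$.
\end{lem}

\begin{proof}
Take $u$ with the sign of $u_\infty$ and with valuations congruent to those of the $u_p$ modulo $2$. By reciprocity we need $\chi_r({\rm Frob}_q)=\sum(u_v,r)_v$ for all $S$-units $r$. This prescription is trivial on $-ab$ and $-cd$. The largest multiquadratic subfield of $\Q(\theta,\theta')$ is $\Q(\sqrt{-ab},\sqrt{-cd})$. So some $g\in\Gamma$ fixing $\theta$ and $\theta'$ has the prescribed values.
\end{proof}

\subsection{The genus one quotient}

Put $\Omega_0=\Q(\zeta_8,a^{1/4},b^{1/4},c^{1/4},d^{1/4})$ and $E=E_{ab}$. The curve $D_t$ is a torsor under $E^t$. It is the twist of $D_1$ by the involution $Z\mapsto-Z$, whose fixed points are the $w_i$. We have $w_1-w_2=w_3-w_4=T$.

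\begin{prop}\label{A}
In $O_B(|S_1|)$ steps one obtains a squarefree multiple $t$ of $\ell$ and a point $R\in D_t(\Q)$ with the following properties.
\begin{itemize}
\item[(i)] $\tau_v/t$ is a square for all $v\in S_1$.
\item[(ii)] At each prime $p\mid t$ outside $S_1$, both $-b/a$ and $-d/c$ are fourth powers. Among these primes there are a prime $p_1\ne\ell$ with $p_1\equiv3\bmod4$ and a prime $p_2$ that splits completely in $\Omega_0$.
\item[(iii)] For $v\in S_1\setminus\Pi_a$ we have $R\in(x_v:y_v:Z_v)+2E^t(\Q_v)$ for some square root $Z_v$ of $\tau_v/t$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{The initial twist.} Choose $B$ primes congruent to $3\bmod4$ at which $-ab$ and $-cd$ are squares. Put $u_p=p$ at these primes and at $\ell$, and put $u_v=\tau_v$ on $S_1$. At all these places $(u_v,-ab)_v=(a,-ab)_v$ and $(u_v,-cd)_v=(-c,-cd)_v$. So Lemma \ref{base} applies and gives $t_0=uq$. We apply \S3 to the single curve $F=F_{ab}$, with $\Omega=\Omega_0$ and with $S$ the set of all places used so far. Here $\Delta=\la-1,2,a,b,c,d\ra$, and we drop the index $j$.

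By Lemma \ref{loc} we have $1\le m\le3B+2$. Changing the choice of $\tau_{p_*}$ changes $q\bmod4$. This changes the term of $m$ at $q$ by one and affects no other term. So we may assume that $m$ is odd.

\emph{The choice of $\Lambda$.} Since $D_{t_0}$ is locally soluble, $at_0\in L$. On $\Pi_a$ the components of $L$ and $L^\perp$ are $\la ab\ra$ and $\la-ab\ra$. At $\ell$ the component of $L^\perp$ is trivial. So (\ref{types}) gives
$$L\cap\Phi=\la ab,at_0\ra,\qquad L\cap\Delta=\la ab\ra,\qquad L^\perp\cap\Phi=\la-ab\ra.$$
Take $m-1$ disjoint pairs of primes in $\Pi_a$, all of one type and congruent to $3\bmod 4$. To each pair attach the vector of $W$ equal to $ab$ at these two primes and trivial elsewhere. Let $V_0\subset L$ be the span of these vectors. For $u\in\Phi$ and $p\in\Pi_a$, the symbol $(u,ab)_p$ depends only on the type of $p$. Hence $\Phi'=\Phi+V_0$ is isotropic.

Primes of every type remain unused. Looking at these and at $\ell$, we see that the sum is direct and that $L^\perp\cap\Phi'=\la-ab\ra+(L^\perp\cap V_0)=\la-ab\ra$. Lemma \ref{lag} applies with $k=0$. It gives $\Lambda$ satisfying (\ref{hyp}), and by counting dimensions
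\begin{equation}\label{V}
\Lambda\cap L=\la ab,at_0\ra\oplus V_0 .
\end{equation}
Proposition \ref{red} gives $t_1$ realising $\Lambda$, with $\Sel_2(F^{t_1})=\la\delta^{t_1},x_0\ra$ of dimension $2$.

\emph{A linear form.} We define $\omega:\Lambda\to\F_2$ as follows. If $\nu x_0$ has odd valuation at $\ell$, put $\omega(u)=(u,ab)_\ell$. Otherwise the component of $\nu x_0$ in $V_0$ is non-trivial at some prime $p$. We then take an unused $p'$ of the same type and put $\omega(u)=(u,ab)_\ell+(u,ab)_p+(u,ab)_{p'}$. In both cases $\omega(t_1)=\omega(\nu x_0)=1$, and $\omega$ vanishes on $\Delta$ and on norms from $\Q(\sqrt{ab})$. Take $g\in\Gamma_\Omega$ with $\chi_u(g)=\omega(u)$ for $u\in R_{t_1}$.

\emph{Lifting.} We apply Proposition \ref{lift} to $G=P=E$, $\rho=2$ and $Y=D_1$, with $S_0=S_1\setminus\Pi_a$ and with the points above $(x_v:y_v)$. For $\Gamma_0$ we take the absolute Galois group of $\Q(\sqrt{ab})=\Q(E[2])$; the polynomial $ax^4+b$ remains irreducible over this field. By Lemma \ref{pair}(i) and (ii), with $r=2$, each $t=t_1q'q$ realises $\Lambda$ and has $\dim\Sel_2(F^t)=2$.

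Let $x\in\mathcal S^t$. Then $\nu x\in R_t$ is a norm from $\Q(\sqrt{ab})$, so $\omega(\nu x)=0$. By Lemma \ref{pair}(i), $\nu x$ has even valuation at $q$. So $x$ becomes unramified at $q$ after adding, if necessary, the Kummer class of $T$. This proves (a).

Suppose that $x$ vanishes on $\Gamma_\Omega$. Then $\nu x\in\Delta$, and (\ref{types}) gives $\nu x\in\la-ab\ra$. The class $y$ is a Selmer class with $\nu y=-ab$. So $x$ or $x+y$ equals $\chi_uT$ with $u\in\Delta$. The conditions on $\Pi_a$ and (\ref{types}) give $u\in\la ab\ra$, so $\chi_uT=0$. Finally, $o_t(y)$ is the Cassels--Tate pairing of $D_t$ with itself, which is zero. This proves (b).

We obtain $t$ and an everywhere locally soluble $2$-covering $D'\to D_t$ to which a point $(x_v:y_v:Z_v)$ lifts for each $v\in S_0$. By Theorem \ref{conv}, $\Sha(E^t)[2^\infty]$ is killed by $\phi$, hence by $2$. So $[D_t]=2[D']=0$, and $D_t$ has a rational point $R$.

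It follows that $ab$ and $at$ come from $F^t(\Q)$. By (\ref{V}), the group $\Sel_2(E^t)$ is then generated by the images of $E^t(\Q)$ and of $V_0$. The fibre of $D'$ over $R$ defines a class in $\Sel_2(E^t)$. After translating $R$ by $E^t(\Q)$, this class comes from $V_0$, so it is trivial on $S_0$. Thus $R$ lifts to $D'(\Q_v)$ for $v\in S_0$, which gives (iii). Properties (i) and (ii) hold by construction.
\end{proof}

\subsection{The Prym surface}

Fix $t$ and $R=(x_R:y_R:Z_R)$ as in Proposition \ref{A}, with $x_R,y_R$ coprime integers. Note that $Z_R\neq0$. Let $\pi:C_t\to D_t$ be given by $Z=z^2$, with covering involution $\iota$ and ramification points $\tilde w_i$. Let $P$ be the kernel of the norm map on Jacobians. It is an abelian surface, and
$$Y=\{\mathfrak d\in\Pic^1(C_t):\ \pi_*\mathfrak d=R\}$$
is a $P$-torsor on which $\iota$ acts compatibly with $-1$. Its twist $Y^s$ is defined in the same way from $C_{ts^2}\to D_t$, $Z=sz^2$. The fixed points of $\iota$ on $Y$ are the classes $\tilde w_i+\pi^*\xi$ with $2\xi=R-w_i$. These $16$ classes are distinct because $C_t$ is not hyperelliptic.

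Put $A_1=-a^2bt$ and $A_2=-ab^2t$. The quotients of $C_t$ by $x\mapsto-x$ and $y\mapsto-y$ have Jacobians $E_{A_1}$ and $E_{A_2}$, and each of these embeds in $P$. The principal polarisation has type $(2,2)$ on their product and type $(1,2)$ on $P$. So $E_{A_1}\times E_{A_2}\to P$ has degree $2$. Its kernel is rational and meets neither factor, so it is $\la(T,T)\ra$. Composing with $\psi\times\psi$ gives an isogeny
$$\rho:G=F_1\times F_2\to P,\qquad K\subset G[2],\qquad K^*=G[2]/\la(T,T)\ra .$$
Put $\Omega_1=\Omega_0(t^{1/4})$ and $\Omega=\Omega_1(\xi)$, where $2\xi=R-w_1$. Then $\Omega/\Q$ is a Galois $2$-extension of degree at most $2^{14}$, unramified at the primes not dividing $2abcdt$. All $16$ fixed points are defined over it.

\begin{lem}\label{gal}
The group $\Gal(\Omega/\Omega_1)$ is all of $E[2]$, and it is the commutator subgroup of $\Gal(\Omega/\Q(i))$. We have $\Delta=\la-1,2,a,b,c,d,t\ra$. The absolute Galois group $\Gamma_0$ of $\Q(\sqrt{at},\sqrt{bt})=\Q(G[2])$ acts transitively on the $16$ fixed points.
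\end{lem}

\begin{proof}
The extension $\Omega_1/\Q(i)$ is abelian. So the commutator subgroup lies in $\Gal(\Omega/\Omega_1)\subset E[2]$, and it is a Galois submodule. The function $(x-i\theta y)/(x+i\theta y)$ has divisor $2(w_3-w_4)$. Evaluating it at $R-w_1$ shows that the character $\Gal(\Omega/\Omega_1)\to E[2]/\la T\ra$ is the Kummer character of $x_R^2+\theta^2y_R^2$.

This element of $\Q(i,\sqrt{ab})$ has norm $at$ modulo squares. So its square root generates an extension of $\Q(i)$ with dihedral Galois closure of order $8$, and the character is non-trivial on commutators. The only submodule of $E[2]$ not contained in $\la T\ra$ is $E[2]$. This proves the first assertion.

It follows that every quadratic subfield of $\Omega$ lies in $\Omega_1$, and Kummer theory gives $\Delta$. Finally, $ax^4+b$ is irreducible over $\Q(\sqrt{at},\sqrt{bt})$. So $\Gamma_0$ is transitive on the $w_i$, and by the first assertion it is transitive on the $16$ points.
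\end{proof}

\begin{lem}\label{s0}
One step gives a squarefree integer $s_0$, prime to $\ell$, with the following properties.
\begin{itemize}
\item[(i)] $Y^{s_0}$ is everywhere locally soluble, and $s_0$ is a non-square unit at $p_2$.
\item[(ii)] $ts_0^2/\tau_v$ is a fourth power for $v\in S_1$. At all other primes dividing $ts_0$, both $-b/a$ and $-d/c$ are fourth powers.
\item[(iii)] If $(a,b)$ is balanced, then $m(A_1s_0^2)$ and $m(A_2s_0^2)$ are odd and at least $3$.
\end{itemize}
\end{lem}

\begin{proof}
Let $S'$ consist of $S_1$ and the primes dividing $t$. We choose $s_v$ for $v\in S'$ such that $Y^{s_v}(\Q_v)\ne\emptyset$.
\begin{itemize}
\item For $v\in S_1\setminus\Pi_a$ take $s_v=Z_v$. If $R=(x_v:y_v:Z_v)+2\xi_v$, then $(x_v:y_v:1)+\pi^*\xi_v$ is a point of $Y^{s_v}$.
\item For $p\in\Pi_a$ take $s_p=Z_R$, so that $R$ itself lifts. Here $ts_p^2=ax_R^4+by_R^4$ has even valuation, so it equals $b$, that is $\tau_p$, modulo fourth powers.
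\item For $p\mid t$ outside $S_1$, some $w_i$ is defined over $\Q_p$, and $E^t(\Q_p)/2$ is represented by $2$-torsion points. So $R-w_i\in2E^t(\Q_p)$ for a suitable $i$. This gives a fixed point over $\Q_p$, and any $s_p$ will do. We take $s_{p_2}$ a non-square unit, $s_{p_1}\in\{1,p_1\}$, and $s_p=1$ otherwise.
\end{itemize}
We check the hypotheses of Lemma \ref{base}. The quaternion algebra $(Z/y^2,-ab)$ is unramified on $D_t$, because $-ab$ is a square in $\Q(\theta)$. Its evaluation map is therefore constant on cosets of $2E^t(\Q_v)$. It follows that $(s_v,-ab)_v=(Z_R,-ab)_v$ for all $v\in S'$; at the primes outside $S_1$ both sides vanish. For $p\notin S'$, either $Z_R$ is a unit or $-ab$ is a square. So $\sum_{v\in S'}(s_v,-ab)_v=0$ by reciprocity.

Next take $p\mid c$ with $p>B$ and $p\equiv3\bmod4$. There $s_p$ is a unit and $Y$ has good reduction, so we may replace $s_p$ by $-s_p$. This changes $(s_p,-cd)_p$, but not $(s_p,-ab)_p$, $(s_p,-1)_p$ or $ts_p^2$. So we may assume that $\sum_{v\in S'}(s_v,-cd)_v=0$.

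Lemma \ref{base} now gives $s_0=uq$. By Lemma \ref{gal} we may multiply the Frobenius used there by an element of the commutator subgroup of $\Gal(\overline\Q/\Q(i))$ so that it also fixes $\xi$. Then $Y^{s_0}$ has a point at $q$. At the remaining primes it has good reduction. This proves (i) and (ii).

By (ii) and the Weil bound, $C_{ts_0^2}$ is everywhere locally soluble. If $(a,b)$ is balanced, the two integers in (iii) have the same parity by Lemma \ref{par}. Changing the choice of $s_{p_1}$ changes $q\bmod4$, and so changes the parity of both. So we can make both odd. By Lemma \ref{loc}, each $p\equiv3\bmod4$ in $\Pi_a$ contributes $1$ to the first integer, and each such $p$ in $\Pi_b$ contributes $1$ to the second. Negative terms, equal to $-1$, occur only at $\infty$, at $q$ and at primes $p\le B$. So (G2) gives (iii).
\end{proof}

\begin{prop}\label{B}
Suppose that $(a,b)$ is balanced. In $O_B(|S_1|)$ further steps one obtains a squarefree $s$, prime to $\ell$ and satisfying Lemma \ref{s0}(ii), such that $Y^s(\Q)\ne\emptyset$.
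\end{prop}

\begin{proof}
We apply \S3 to $\Omega$, $F_1$ and $F_2$, with $s_0$ in the role of $t_0$, and with $S$ consisting of $S_1$ and the primes dividing $ts_0$. Put $\omega(u)=(u,t)_{p_2}$. At $p_2$ the components of $L_j$ and $L_j^\perp$ are $\la t\ra$. So $\omega$ vanishes on $\Delta$, $L_j$ and $L_j^\perp$, whereas $\omega(s_0)=1$.

At $p\in\Pi_a$ we have $A_1s_0^2=-a^2b^2$ and $A_2s_0^2=-ab^3$ modulo fourth powers. By Lemma \ref{loc}, the components of $L_2$ and $L_2^\perp$ there are $\la-ab\ra$ and $\la ab\ra$. The component of $L_1^\perp$ is $\la ab\ra$ if $p\equiv1\bmod4$, and is trivial otherwise. So (\ref{types}) gives $L_1^\perp\cap\Phi=\la bt\ra=\la-A_1\ra$ and $L_2\cap\Phi\subset\la-ab,bt\ra$. The set $\Pi_b$ gives the symmetric statements.

Thus Lemma \ref{lag} applies to $\Phi'=\Phi$ with $k_j\ge2$, and gives $\Lambda$ satisfying (\ref{hyp}). Proposition \ref{red} gives $s_1$. Take $g\in\Gamma_\Omega$ inducing $\omega$ on $R_{s_1}$. We apply Proposition \ref{lift} to $\rho$, $Y$ and $\Gamma_0$, with $S_0=\emptyset$. Since $\Gamma_0$ acts trivially on $G[2]$, Lemma \ref{pair}(i) and (iii) show that each $s=s_1q'q$ realises $\Lambda$ and has $\dim\Sel_2(F_j^s)=2$. By Theorem \ref{conv}, $\Sha(G^s)[2^\infty]=0$.

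Let $x\in\mathcal S^s$, and let $(u_1,u_2)$ be its image under the map induced by $K^*\to K^*/\la T\ra=\F_2^2$. Then $u_j\in\Lambda\cap L_j$, so $\omega(u_j)=0$ and $u_j$ has even valuation at $q$. So $x$ becomes unramified at $q$ after adding, if necessary, the Kummer class of $(T,0)$. This proves (a).

Suppose that $x$ vanishes on $\Gamma_\Omega$, so that $u_j\in L_j\cap\Delta$. The image of $\bar y$ in $H^1(\Q,F_j[2])$ is a Selmer class, because $Y^s$ is locally soluble. It is non-zero since $\bar y(\Gamma_0)=K$, and it vanishes on $\Gamma_\Omega$. So together with $\delta^s$ it spans $\Sel_2(F_j^s)=F_j^s(\Q)/2$. Hence $\nu$ maps this group into $L_j\cap\Delta$, and onto it by (\ref{hyp}).

Modulo the image of $G^s(\Q)$ we may therefore assume that $x=\chi_uT$ with $u\in\Delta\la s\ra$. The local conditions say that $u\in L_1^\perp+L_2^\perp$. Applying $\omega$ gives $u\in\Delta$. On $\Pi_a$ we have $u\in\la ab\ra$, so (\ref{types}) gives $u\in\la ab,bt\ra=\la-A_1,-A_2\ra$. Thus $\chi_uT=0$ in $H^1(\Q,K^*)$. This proves (b).

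So some $Y^s$ is covered by an everywhere locally soluble $G^s$-torsor of order dividing $4$. This torsor has a rational point, and hence so does $Y^s$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{desc}.}
Take $s$ from Proposition \ref{B} if $(a,b)$ is balanced, and $s=s_0$ otherwise. Let $n$ be the multiple of $-ts^2$ by a rational fourth power such that $\val_p(n)=\val_p(\tau_p)$ for $p\in S_1$ and $0\le\val_p(n)\le3$ for all other $p$. Then (i) holds.

Property (ii) holds on $S_1$ by the choice of $\tau_v$. It holds at the other primes dividing $n$ because $-d/c$ is a fourth power there, and at the remaining primes by the Weil bound. In the same way $C_{-n}\cong C_{ts^2}$ is everywhere locally soluble. The fibre of $C_{ts^2}\to D_t$ over $R$ gives (iii).

In the balanced case $\Pic^1(C_{ts^2})$ has a rational point. By local solubility it is represented by a rational divisor. The genus is $3$, so by Riemann--Roch three times this divisor is equivalent to an effective divisor. Its support contains a point of degree $1$ or $3$. \qed

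\section{Two analytic results}

We keep $B$ fixed and allow implied constants to depend on it. Put
$$\LL=\log\log H,\qquad z=\exp(\LL^{10}),\qquad M=\exp(\LL^{13}),\qquad X=H^{1/100},\qquad N=HX^4 .$$

\subsection{Small primes with prescribed Frobenius}

\begin{prop}\label{cheb}
For all but $o(H^4)$ of the general $\alpha$ with $|\alpha|\le H$ and $X_\alpha$ everywhere locally soluble, the following holds. There are $\gg N/(M^2\log H)$ primes $\ell\in[N/M^2,2N/M^2]$ for which Theorem \ref{desc} applies and gives $|m|\le M$.
\end{prop}

\begin{proof}
We may assume that $abcd$ has at most $10\LL$ prime factors. Then fewer than $\LL^2$ steps are needed, and it suffices to carry them out with primes at most $2z$.

Let $\chi$ be an irreducible character of some $\Gal(\Omega_\Sigma/\Q)$ with $[\Omega:\Q]\le2^{14}$, and let $e$ be the product of its ramified primes. The degree of $\chi$ is bounded, since the group has an abelian subgroup of bounded index. The conductor is $\ll e^{O(1)}$, since ramification is tame at odd primes and the local degree at $2$ is bounded. The group is nilpotent, so $\chi$ is cuspidal automorphic \cite[Ch.~3, Thm.~7.1]{AC}. Put $\delta=\LL^{-4}$ and $T_0=\exp(\LL^3)$. Call $e$ \emph{bad} if, for some such $\chi$, the function $L(s,\chi)$ has a zero with $\Re s\ge1-\delta$ and $|\Im s|\le T_0$.

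We use the log-free zero density estimate of \cite[Thm.~1.2]{TZ}: the cuspidal $L$-functions of ${\rm GL}_k/\Q$ with analytic conductor at most $x$ have in total $\ll_k(xT_0)^{c_k\delta}$ zeros in this region. So the number of bad $e\le x$ is $\ll x^{O(\delta)}$. By the classical zero-free region, any fixed $e$ is not bad once $H$ is large. Hence $\sum_{e\ {\rm bad}}e^{-1/2}=o(1)$.

Call a squarefree $e_0>M$ \emph{dangerous} if it has a bad multiple at most $e_0^3$. By the divisor bound there are $\ll x^{1/10}$ dangerous integers up to $x$. The proportion of $\alpha$ for which a squarefree $e$ has all its prime factors in $S_1$ is $\ll e^{-1/2}$. So, after discarding $o(H^4)$ quadruples, no product of primes of $S_1$ is bad or dangerous.

Suppose that $|\Sigma|\le2\LL^2$, that the product of the primes in $\Sigma$ is at most $H^7$, and that no divisor of this product is bad. The Galois group of the maximal $2$-extension of $\Q$ unramified outside $\Sigma$ has $|\Sigma|$ generators. So $[\Omega_\Sigma:\Q]=\exp(O(\LL^2))$ by Schreier's bound. For $z\le x\le H^2$, the explicit formula gives the prime number theorem for each irreducible character with error $O((x^{1-\delta}+x/T_0)\log^3H)$. Hence Chebotarev's theorem for $\Omega_\Sigma/\Q$ holds in $[x,2x]$ with relative error $o(1)$.

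In particular there are $\gg N/(M^2\log H)$ primes $\ell$ in the given range that satisfy the hypotheses of Theorem \ref{desc}. We discard the $H^{o(1)}$ of them which divide a bad integer at most $H^7$.

At each step there are at least $z^{1/2}$ primes $q\in[z,2z]$ with the required Frobenius. Only $\exp(O(\LL^9))$ primes divide a bad integer at most $M^3$, and we choose $q$ outside this set. We claim that no new bad divisor $eq$ appears. If $e\le M^2$, or if $\ell\mid e$, this holds by our choices. Otherwise, the primes chosen earlier have product at most $M$, so the part $e_0$ of $e$ supported on $S_1$ exceeds $M$. Then $eq\le e_0^3$, and $eq$ is not bad because $e_0$ is not dangerous. So the process can continue.
\end{proof}

\subsection{Values of diagonal binary quartic forms}

Call $(c,d)$ \emph{tame} if $H/B\le|c|,|d|\le H$, and $\val_p(cd)\le B$ for $p\le B$, and $\val_p(cd)\le1$ for $p>B$. Call $(c,d,n)$ \emph{soluble} if $(c,d)$ is tame, Theorem \ref{desc}(ii) holds, and $n=m\ell$ with $0<|m|\le M$ and $\ell$ a prime in $[N/M^2,2N/M^2]$.

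\begin{prop}\label{bil}
Let $H$ be large, let $\mathcal B$ be a set of tame pairs, and let $\mathcal G\subset[-N,N]$ be a set of integers. Suppose that $\mathcal B\times\mathcal G$ contains at least $H^2N/M^3$ soluble triples. Then $cx^4+dy^4\in\mathcal G$ for some $(c,d)\in\mathcal B$ and some positive integers $x,y$.
\end{prop}

\begin{proof}
Put $\lambda=\log M$, $Q=\exp(\lambda^3)$, $k_0=\lceil\lambda^5\rceil$ and $N_1=NQ^{-1/4}$. Note that $Q^{k_0}=H^{o(1)}$. Let $\mathbb E$ denote the average over the coprime pairs $(x,y)\in[1,X]^2$ with $\max(x,y)\ge X/M$. For a function $f$ on $\Z$ put $\mathcal Tf(c,d)=\mathbb Ef(cx^4+dy^4)$. We must show that $\sum_{\mathcal B}\mathcal Tf>0$ when $f$ is the indicator function of $\mathcal G$.

Fix a Schwartz function $\varphi\ge0$ which is positive on $[-1,1]$, with $\hat\varphi(0)=1$ and $\hat\varphi$ supported in $[-1,1]$. For $p\le Q$ let $r_p$ be the least power of $p$ exceeding $Q$. Put
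$$\kappa(n)=\frac{\varphi(n/N_1)}{N_1}\sum_{|I|\le k_0}\ \prod_{p\in I}\big(r_p\mathbf 1_{r_p\mid n}-1\big),$$
where $I$ runs over sets of primes $p\le Q$. The Fourier transform $\hat\kappa(\xi)$ is a sum of functions $\hat\varphi(N_1(\xi-\xi_0))$ with disjoint supports. Here $\xi_0$ runs over a set of fractions which includes all those with denominator at most $Q$. Write $f=f_0+f_1$ with $f_0=f*\kappa$.

\emph{The contribution of $f_1$.} Expand $\sum_{c,d}\varphi(c/H)\varphi(d/H)|\mathcal Tf_1(c,d)|^2$ by Fourier inversion, and apply Poisson summation in $c$ and $d$. The result is at most $H^2$ times the average over $(x,y),(x',y')$ of the integral of $|\hat f_1(\xi)\hat f_1(\xi')|$ over the region
$$\|\xi x^4-\xi'x'^4\|\le1/H,\qquad\|\xi y^4-\xi'y'^4\|\le1/H .$$
By symmetry we may replace the integrand by $|\hat f_1(\xi)|^2$.

For fixed $\xi$, the difference $\beta$ of two solutions $\xi'$ satisfies $\|\beta\|\le4X^4/H$, because $x'$ and $y'$ are coprime. It follows that $\|\beta\|\le2/(H\max(x',y')^4)\le 2M^4/N$. Moreover, solutions exist only if $\|\xi D\|\le2X^4/H$, where $D=x^4y'^4-x'^4y^4$. Let $\varpi(\xi)$ be the probability of this event. By Parseval's identity,
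$$\sum\nolimits_{\mathcal B}|\mathcal Tf_1|^2\ll H^2M^4\sup\nolimits_\xi|1-\hat\kappa(\xi)|^2\varpi(\xi).$$
For fixed $x'$, $y$ and $y'-x$, the quantity $D$ is a monic polynomial of degree $8$ in $x$. So $|D|\le X^8Q^{-1/8}$ has probability $\ll Q^{-1/64}$. By Lagrange interpolation, if $D$ is divisible by $q$ at nine distinct integers, then $q$ divides the product of their $36$ differences. So for $q\le X^8$ the event $q\mid D$ has probability $\ll q^{-1/36}$.

If $|D|>X^8Q^{-1/8}$ and $\|\xi D\|\le2X^4/H$, then $\xi$ is within $2Q^{1/8}/N$ of a fraction whose denominator $q$ divides $D$. As $q\le X^8$, this fraction is determined by $\xi$. If $q\le Q$, then $|1-\hat\kappa(\xi)|\ll Q^{-1/8}$. If $q>Q$, then $q\mid D$ has probability $\ll Q^{-1/36}$. By Cauchy--Schwarz we conclude that
\begin{equation}\label{minor}
\sum\nolimits_{\mathcal B}|\mathcal Tf_1|\ll H^2M^2Q^{-1/128}.
\end{equation}

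\emph{The contribution of $f_0$.} Let $\sigma_p=1+\beta_p$ be $r_p$ times the proportion of primitive pairs modulo $r_p$ with $cx^4+dy^4\equiv n$. Let $J$ be the average of $\varphi((cx^4+dy^4-n)/N_1)/N_1$ over the real region that defines $\mathbb E$. Thus $0\le J\ll Q^{1/4}/N$. Coprime pairs are equidistributed in the primitive classes to moduli $H^{o(1)}$, so
$$\sum_{\mathcal B}\mathcal Tf_0=\sum_{\mathcal B\times\mathcal G}J\,\mathfrak S+O(H^2X^{-1/2}),\qquad\mathfrak S=\sum_{|I|\le k_0}\prod_{p\in I}\beta_p .$$
We show that $\mathfrak S$ is nearly always close to the non-negative number $\prod_{p\le Q}\sigma_p$.

Redefine $\beta_p$ to be $0$ when $\val_p(cd)$ violates the tameness bound; this does not affect $\mathcal B$. Then $\beta_p$ is a function of $(c,d,n)$ modulo $r_p$ with mean zero. Hensel's lemma gives $\beta_p=O(1)$, and the Weil bound gives $\beta_p=O(p^{-1/2})$ when $p\nmid cdn$. So $\beta_p^2$ has mean $O(1/p)$. For independent uniform residues, it follows that $\exp(\pm\sum\beta_p)$, $\exp(\sum\beta_p^2)$ and $\mathfrak S^2$ all have mean $e^{O(\lambda)}$.

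The mean of $\mathfrak S^2$, and the moments of order $k\le\lambda^4$ of $\sum\beta_p$ and $\sum\beta_p^2$, involve only moduli $H^{o(1)}$. So they change by $o(1)$ if we average instead over the integer points of $[-H,H]^2\times[-N,N]$. Over this box the moments are therefore at most $k!\,e^{O(\lambda)}$. Put $\Theta=\max(|\sum\beta_p|,\sum\beta_p^2)$. By Markov's inequality, for $u=\lambda^2$ and $u=\lambda^4$,
\begin{equation}\label{tail}
\text{the proportion of triples in the box with $\Theta>u$ is $\ll e^{-u/2}$.}
\end{equation}
For complex $\zeta$ with $|\zeta|=2$ we have $|\prod(1+\zeta\beta_p)|\le e^{4\Theta}$. By Cauchy's estimate, $|\mathfrak S-\prod\sigma_p|\le e^{4\Theta}2^{-k_0}$. We use this when $\Theta\le\lambda^4$, and we use (\ref{tail}) and Cauchy--Schwarz for the other triples. This gives
\begin{equation}\label{major}
\sum_{\mathcal B}\mathcal Tf_0\ \ge\sum_{\mathcal B\times\mathcal G,\ \Theta\le\lambda^2}J\prod_{p\le Q}\sigma_p-O(H^2e^{-\lambda^4/5}).
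\end{equation}
By (\ref{tail}), at least $H^2N/(2M^3)$ soluble triples occur in this sum. Fix one of them.

If $B<p\le Q$ and $p\nmid m$, then $p\nmid n$ and $\sigma_p\ge1/2$. This follows from the Weil bound if $p\nmid cd$, and from local solubility otherwise. For every $p$, a primitive solution and Hensel's lemma give $\sigma_p\ge p^{-\val_p(cd)-4}$. So the factors $\sigma_p<1/2$ have product $\gg M^{-5}$. The other factors have product at least $\exp(\sum\beta_p-\sum\beta_p^2)\ge e^{-2\lambda^2}$.

By real solubility we may assume that $n/c>0$. We have $N/M^2\le|n|\le2N/M$. So for $1\le y\le X/M$ the equation $cx^4+dy^4=n$ has a root $x\in[2X/M,X/2]$. The inequality $|cx^4+dy^4-n|\le N_1$ holds on an interval of length $\gg XN_1/N$ around this root. Hence $J\gg1/(MN)$.

So the right-hand side of (\ref{major}) is $\gg H^2e^{-3\lambda^2}$. This exceeds (\ref{minor}), since $Q=e^{\lambda^3}$.
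\end{proof}

\section{Diagonal quartic surfaces over $\Q$}

\noindent\emph{Proof of Theorems B and C.}
For fixed $B$, condition (G2) fails for only $o(H^4)$ quadruples with $|\alpha|\le H$. This follows from the Chinese remainder theorem and the divergence of $\sum1/p$ in each odd class modulo $8$. The quadruples that fail (G1), or have a coefficient of absolute value less than $H/B$, have upper density $O(1/B)$.

Suppose that Theorem B is false. After permuting the coefficients, we find $\epsilon>0$, an integer $B$ and arbitrarily large $H$ for which at least $\epsilon H^4$ quadruples have all of the following properties:
\begin{itemize}
\item $\alpha$ is general, and its coefficients have absolute value in $[H/B,H]$;
\item $X_\alpha$ is everywhere locally soluble, and the pair $(a,b)$ is balanced;
\item the conclusion of Proposition \ref{cheb} holds;
\item $X_\alpha$ has no point of degree $1$ or $3$.
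\end{itemize}
For some $(a,b)$, the corresponding set $\mathcal B$ of pairs $(c,d)$ has at least $\epsilon H^2/4$ elements. Let $\mathcal G$ be the set of $n$ with $0<|n|\le N$ for which the curve $ax^4+by^4+nz^4=0$ has a point of degree $1$ or $3$.

By Theorem \ref{desc} and Proposition \ref{cheb}, each $(c,d)\in\mathcal B$ belongs to $\gg N/(M^2\log H)$ soluble triples in $\mathcal B\times\mathcal G$; different primes $\ell$ give different $n$ because $\ell>M$. So Proposition \ref{bil} applies. It gives $(c,d)\in\mathcal B$ and integers $z_0,w_0$ with $n=cz_0^4+dw_0^4\in\mathcal G$. The map $(x:y:z)\mapsto(x:y:z_0z:w_0z)$ embeds the curve $ax^4+by^4+nz^4=0$ in $X_\alpha$. So $X_\alpha$ has a point of degree $1$ or $3$, a contradiction.

The same argument, with Theorem \ref{desc}(iii) in place of (iv), shows that the everywhere locally soluble $X_\alpha$ with no point of degree at most $2$ have density zero. The everywhere locally soluble surfaces have positive density, so Theorem C follows. \qed

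\medskip
\noindent\emph{Proof of Theorem A.}
If the coefficients are squarefree, or pairwise coprime, then their valuations at any prime take at most two values. By Proposition \ref{two} and Theorem B, the exceptions have density zero among all quadruples.

It remains to see that the two families have positive lower density. Consider the squarefree, pairwise coprime quadruples with $a>0>b$ and $a\equiv-b\equiv1$ modulo $16\prod_{p\le200}p$. They have positive density, by the usual sieve for conditions modulo $p^2$. They are soluble at $\infty$ and at $p\le200$, because $-a/b$ is a fourth power there. At larger primes three coefficients are units, and the Weil bound gives a point. \qed

\end{document}
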